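\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Quasi-similarity, Pinsker factors and the class of Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ryzhikov and Thouvenot showed that the Bernoulli actions of a countably infinite group are quasi-similar to one another, and asked whether their class contains anything else. We prove that it contains every K-automorphism. More generally, a free ergodic action of any countably infinite group with positive Rokhlin entropy is quasi-similar to the direct product of its outer Pinsker factor and a Bernoulli action. For amenable groups it follows that two free ergodic actions of positive entropy are quasi-similar exactly when their Pinsker factors are. For every non-amenable group the Bernoulli class also contains an action of zero Rokhlin entropy.
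\end{abstract}

\section{Introduction}

Measure-preserving actions can be compared through the operators that intertwine them. An operator $J$ between the $L^2$-spaces of two probability spaces is \emph{Markov} if it is positive and $J1=1$, $J^*1=1$. A unitary intertwining operator gives a spectral isomorphism, and a unitary Markov one gives an isomorphism. Between these lies \emph{quasi-similarity}, which goes back to Vershik \cite{V}. As in \cite{RT}, we call two actions quasi-similar if some intertwining Markov operator is injective and has dense range. This is an equivalence relation, as one sees by taking adjoints and products. If only density of the range is required, the target action is called a \emph{quasi-image} of the other.

Fr\k{a}czek and Lema\'nczyk \cite{FL} found quasi-similar automorphisms that are not weakly isomorphic. They proved that zero entropy and the K-property pass to quasi-images, and asked whether the Bernoulli property does too \cite[Problem 1]{FL}. Ryzhikov and Thouvenot \cite{RT} proved that any two Bernoulli actions of a countably infinite group are quasi-similar, so the value of the entropy is not preserved. They left two questions. Can a non-Bernoulli action be quasi-similar to a Bernoulli one? Can two actions of completely positive entropy fail to be quasi-similar?

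These questions are related to Pinsker's conjecture \cite{P} that an ergodic automorphism is the direct product of a zero-entropy automorphism and a K-automorphism. Ornstein \cite{O} disproved it. Austin \cite{Au} showed that a Bernoulli factor can always be split off with a remainder of arbitrarily small entropy. Our main result (Theorem~\ref{main}) says that, up to quasi-similarity, the conjecture holds with a Bernoulli second factor and for all countably infinite groups: \emph{a free ergodic action of positive Rokhlin entropy is quasi-similar to the product of its outer Pinsker factor and a Bernoulli action.}

For amenable groups this reduces the classification of free ergodic actions to the case of zero entropy (Theorem~\ref{amen}). In particular, \emph{the K-automorphisms form a single quasi-similarity class}. For automorphisms, the first question of \cite{RT} therefore has a positive answer, while the second question and the problem of \cite{FL} have negative answers. For non-amenable groups the Bernoulli class contains even actions of zero Rokhlin entropy (Theorem~\ref{nonamen}).

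The proofs rest on a criterion for quasi-similarity, Theorem~\ref{crit}, which involves no entropy. It contains the theorem of \cite{RT} and uses no isomorphism theorem for Bernoulli actions. Two of its ingredients have precedents in this subject: convex combinations of intertwining operators appear in \cite{FL}, and infinite tensor powers of a Markov operator in \cite{RT}. We combine them with Bonami's inequality \cite{Bo} and a category argument. Baire's theorem has been used before to produce joinings with prescribed properties, for instance in \cite{BKS}.

\section{Quasi-similarity of actions with Bernoulli factors}

Throughout, $G$ is a countably infinite group, actions preserve a standard probability measure, and Bernoulli actions have a nontrivial base. Functions are real, and $\sigma$-algebras are taken modulo null sets. For an action $T$, a function $f$ and a finite set $F\subset G$ we write
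$$f_g=T_gf=f\circ T_g^{-1},\qquad f_F=\prod_{g\in F}f_g .$$
The letter $B$ denotes the Bernoulli action on $Y=\{-1,1\}^G$ with the uniform product measure. Its coordinates $y_g$ satisfy $B_gy_h=y_{gh}$, and the Walsh functions $y_F$ form an orthonormal basis of $L^2(Y)$.

Fix an action $R$ on a space $Z$, possibly a single point. An \emph{extension} of $R$ is an action $T$ on $(X,\mu)$ together with a factor map onto $R$. Functions on $Z$ are regarded as functions on $X$, and $\E_Z$ is the conditional expectation. An \emph{$R$-operator} is a Markov operator $J$ that intertwines two extensions of $R$ and commutes with multiplication by $L^\infty(Z)$. Adjoints, products and convex combinations of $R$-operators are $R$-operators. Each of them is the identity on $L^2(Z)$ and satisfies $\E_ZJ=\E_Z$. Since $|Jf|^r\le J|f|^r$, we get
\begin{equation}\label{jensen}
\E_Z|Jf|^r\le \E_Z|f|^r,\qquad r\ge1 .
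\end{equation}
Put
$$D(T|R)=\{cKy_e:\ c\ge0,\ K \text{ is an $R$-operator from } R\times B \text{ to } T\}.$$
This is a linear subspace of $L^2(X)\ominus L^2(Z)$, because the operators $K$ form a convex set and can be composed with the symmetry $y\mapsto -y$. If $Z$ is a point we write $D(T)$.

\begin{theorem}\label{crit}
Let $T$ be an extension of $R$ such that
\begin{itemize}
\item[\rm(a)] $T$ has a Bernoulli factor independent of $Z$;
\item[\rm(b)] $D(T|R)$ is dense in $L^2(X)\ominus L^2(Z)$.
\end{itemize}
Then $T$ is quasi-similar to $R\times B'$ for every Bernoulli action $B'$, by means of an $R$-operator.
\end{theorem}

The plan is to work with operators that improve integrability in both directions. Such an operator almost annihilates certain products of $k$ independent functions, with an error exponentially small in $k$. Another operator of the same class sends such a product to a much larger multiple of a prescribed vector. Adding a little of the second operator to the first brings that vector close to the range. Dense range is therefore typical, and by symmetry so is injectivity. We need three lemmas.

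\medskip\noindent\textbf{Riesz products.}
Let $\widehat X=X\times[0,1]^G$, where the new coordinates $t_g$ are uniform and are independent of each other and of $X$. Extend the action by $T_gt_h=t_{gh}$. The first lemma is the classical Riesz product construction for a multiplicative system of functions.

\begin{lemma}\label{riesz}
Let $d$ be a function on $\widehat X$ with $|d|\le1$ and $\E_Zd_F=0$ for all nonempty finite $F\subset G$. Then there is an $R$-operator $K$ from $R\times B$ to $T$ such that $Ky_F=\E(d_F|X)$ for all $F$.
\end{lemma}

\begin{proof}
Given a point of $\widehat X$, choose the signs $y_g$ independently, with means $d_g$. The resulting measure $\lambda$ on $\widehat X\times Y$ satisfies $\int\psi\, y_F\,d\lambda=\int\psi\, d_F$ for all bounded $\psi$ on $\widehat X$, so it is invariant. If $\psi$ is a function on $Z$ and $F\neq\emptyset$, this integral vanishes. Hence $\lambda$ projects onto the product measure on $Z\times Y$. Take for $K$ the restriction of $\E_\lambda(\,\cdot\,|X)$ to $L^2(Z\times Y)$.
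\end{proof}

Suppose that (a) holds, and let $(\omega_g)$ be the independent coordinates of the Bernoulli factor. Choose a set $A$ depending only on $\omega_e$, with $0<\mu(A)<1$, and put
$$v=\one_A-\mu(A),\qquad s=\mu(A)(1-\mu(A)).$$
Then $|v|\le1$, $\E_Zv_F^2=s^{|F|}$, and $\E_Z(v_Fv_{F'})=0$ for $F\ne F'$. Call a finite set $F$ \emph{asymmetric} if $gF\neq F$ for all $g\ne e$.

\begin{lemma}\label{marker}
Let $F$ be finite and nonempty. Let $u$ depend only on $Z$ and on $\omega_h$, $h\in F$, and suppose that $|u|\le1$ and $\E_Zu=0$. Then some $R$-operator $K$ from $R\times B$ to $T$ satisfies $Ky_e=u/|FF^{-1}|$. If $u=v_F$ and $F$ is asymmetric, then also
\begin{equation}\label{gain}
K^*v_F=\frac{s^{|F|}}{|FF^{-1}|}\,y_e .
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be the indicator of the event that $t_e<t_h$ for all $h\in FF^{-1}\setminus\{e\}$. Its mean is $1/|FF^{-1}|$. If $g\ne g'$ and $gF$ meets $g'F$, then $m_gm_{g'}=0$.

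Put $d=mu$, and let $Q\subset G$ be finite and nonempty. Either $m_Q=0$, or the sets $gF$, $g\in Q$, are disjoint. In the second case the functions $u_g$, $g\in Q$, are independent given $Z$ and have conditional mean zero. In both cases $\E_Zd_Q=\E m_Q\cdot\E_Zu_Q=0$. Lemma~\ref{riesz} gives $K$ with $Ky_Q=(\E m_Q)\,u_Q$, which proves the first assertion.

Now let $u=v_F$. In the expansion $K^*v_F=\sum_Q\E_Z(v_F\,Ky_Q)\,y_Q$ a term can be nonzero only if the sets $gF$, $g\in Q$, are disjoint. Then $u_Q=v_{QF}$, and orthogonality forces $QF=F$. Hence $Q=\{g\}$ with $gF=F$, so $g=e$. The remaining term is \eqref{gain}.
\end{proof}

\noindent\textbf{Hypercontractive operators.}
Let $n\ge2$ be an integer. Call an $R$-operator $J$ \emph{$n$-hypercontractive} if
\begin{equation}\label{hyper}
(\E_Z|Jf|^n)^{1/n}\le(\E_Zf^2)^{1/2}\quad\text{a.e., for every } f\in L^2 .
\end{equation}
The basic example is the self-adjoint $R$-operator $N$ on $L^2(Z\times Y)$ given by
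$$N(\varphi\, y_F)=\rho^{|F|}\varphi\, y_F,\qquad \varphi\in L^2(Z),\quad \rho=(n-1)^{-1/2}.$$
It changes each sign independently with probability $(1-\rho)/2$. Bonami's inequality \cite{Bo} states that on $Y$ this operator is a contraction from $L^2$ to $L^n$. Applied on each fibre, it gives \eqref{hyper} for $N$. By \eqref{jensen}, a product of $R$-operators is $n$-hypercontractive as soon as one of its factors is.

\begin{lemma}\label{small}
Let $T$ satisfy {\rm(a)}, and let $J$ be an $R$-operator defined on $L^2(X)$ whose adjoint is $n$-hypercontractive. For every $k\ge3$ there is an asymmetric set $F$ with $|F|=k$ and
$$\|Jv_F\|_2\le(4/n)^{k/4}.$$
\end{lemma}

\begin{proof}
Choose a sequence in $G$ in which each term lies outside $WW^{-1}W$, where $W$ is the set of preceding terms. The terms are distinct, and every finite set $F$ of at least three of them is asymmetric. Indeed, suppose that $gF=F$ with $g\neq e$. Let $b$ be the last element of $F$, and choose $b'\in F$ different from $b$ and $g^{-1}b$. Then $gb'$, $b'$ and $g^{-1}b$ all precede $b$, although $b=(gb')(b')^{-1}(g^{-1}b)$.

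Take disjoint $n$-element sets $Q_1,\dots,Q_k$ of terms of the sequence, with union $Q$. Let $\F$ be the family of the $n^k$ sets formed by taking one element from each $Q_i$. For $\sigma\in[-1,1]^Q$ put
$$u^\sigma=\sum_{F\in\F}\Big(\prod_{h\in F}\sigma_h\Big)v_F,\qquad \psi^\sigma=J^*Ju^\sigma .$$
By orthogonality, $\E_Z(u^\sigma)^2\le n^k$. So \eqref{jensen} and \eqref{hyper} give $\|\psi^\sigma\|_n\le n^{k/2}$.

For fixed $x\in X$ the number $\psi^\sigma(x)$ is an affine function of each $\sigma_h$, and is therefore maximized at a vertex of the cube. Substituting $\sigma_h=v_h(x)$, we obtain
$$\sum_{F\in\F}v_F(x)\,(J^*Jv_F)(x)\le\max_{\sigma\in\{-1,1\}^Q}|\psi^\sigma(x)| .$$
There are $2^{kn}$ vertices, so integration yields
$$\sum_{F\in\F}\|Jv_F\|_2^2\le\Big(\sum_{\sigma\in\{-1,1\}^Q}\|\psi^\sigma\|_n^n\Big)^{1/n}\le2^kn^{k/2}.$$
Thus $\|Jv_F\|_2^2\le2^kn^{-k/2}$ for some $F\in\F$.
\end{proof}

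\begin{proof}[Proof of Theorem~\ref{crit}]
The extension $R\times B'$ satisfies (a), and by Lemma~\ref{marker} it satisfies (b). So it suffices to prove that any two extensions $T$ on $X$ and $T'$ on $X'$ satisfying (a) and (b) are quasi-similar by means of an $R$-operator.

Let $s,s'$ be the numbers attached above to their Bernoulli factors, and fix $n\ge64\min(s,s')^{-4}$. Let $\M$ be the set of $R$-operators $J:L^2(X)\to L^2(X')$ such that both $J$ and $J^*$ are $n$-hypercontractive. It contains $\E_Z$. It is convex by the conditional Minkowski inequality, and closed in the operator norm by the conditional Fatou lemma. Thus $\M$ is a nonempty complete metric space.

For $f\in D(T'|R)$ and $\varepsilon>0$ consider the open set
$$U(f,\varepsilon)=\{J\in\M:\ \|Ju-f\|_2<\varepsilon\text{ for some }u\in L^2(X)\}.$$
We claim that it is dense. Write $f=cK_0y_e$, where $c\ge0$ and $K_0$ is an $R$-operator from $R\times B$ to $T'$. Fix $J\in\M$ and $0<\delta<1$. For $k\ge3$, Lemma~\ref{small} and the choice of $n$ give an asymmetric $k$-element set $F$ with
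$$\|Jv_F\|_2\le(s/2)^k .$$
Let $K$ be the operator of Lemma~\ref{marker} for $u=v_F$, and put $L=K_0NK^*$. Both $L$ and $L^*$ have $N$ as a factor, so $L\in\M$. By \eqref{gain},
$$Lv_F=\theta K_0y_e,\qquad\theta=\frac{\rho s^k}{|FF^{-1}|}\ge\frac{\rho s^k}{k^2}.$$
The operator $J_\delta=(1-\delta)J+\delta L$ belongs to $\M$, lies within $2\delta$ of $J$, and satisfies
$$\Big\|J_\delta\Big(\frac{c\,v_F}{\delta\theta}\Big)-f\Big\|_2\le\frac{c\,\|Jv_F\|_2}{\delta\theta}\le\frac{c\,k^2}{\delta\rho\,2^k}.$$
For large $k$ this is less than $\varepsilon$, which proves the claim.

Intersect the sets $U(f,1/j)$ over $j\ge1$ and over $f$ in a countable dense subset of $D(T'|R)$. By (b), and because $R$-operators fix $L^2(Z)$, every $J$ in this residual set has dense range. Exchanging $T$ and $T'$ shows that $J^*$ also has dense range for a residual set of $J\in\M$. By Baire's theorem some $J$ has both properties. It is injective and has dense range.
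\end{proof}

\begin{corollary}\label{image}
An action that has a Bernoulli factor is quasi-similar to $B$ if and only if it is a quasi-image of a Bernoulli action.
\end{corollary}

\begin{proof}
Necessity is clear. Suppose that $J$ intertwines a Bernoulli action $B'$ with $T$ and has dense range. By Lemma~\ref{marker}, $D(B')$ is dense among the functions of mean zero. Since $JD(B')\subset D(T)$, condition (b) holds with $Z$ a point.
\end{proof}

For non-amenable groups we do not know the answer to the following question: \emph{is every free quasi-image of a Bernoulli action quasi-similar to $B$?}

\section{Rokhlin entropy and the Pinsker factor}

Let $T$ be ergodic, and let $\sigma_G(\xi)$ be the invariant $\sigma$-algebra generated by a family of sets $\xi$. The outer Rokhlin entropy of $\xi$ relative to an invariant $\sigma$-algebra $\cZ$ is
$$h(\xi|\cZ)=\inf\{H(\gamma|\cZ):\ \gamma\text{ is a countable partition},\ \xi\subset\sigma_G(\gamma)\vee\cZ\}.$$
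We omit $\cZ$ when it is trivial, and write $h(T|\cZ)$ and $h(T)$ when $\xi$ consists of all measurable sets. The \emph{outer Pinsker algebra} is
$$\Pi=\{A:\ h(\{A\})=0\}.$$
A join of partitions of entropies less than $\varepsilon2^{-i}$, $i\ge1$, has entropy less than $\varepsilon$. Hence $\Pi$ is an invariant $\sigma$-algebra and $h(\Pi)=0$. The corresponding factor is denoted by $T_\Pi$.

We quote two results, valid for every invariant $\cZ$. The first is subadditivity \cite{AS}, see also \cite[Section 2]{S1}:
$$h(T)\le h(\cZ)+h(T|\cZ).$$
The second is Seward's relative form of Sinai's theorem \cite{S1}: \emph{if $T$ is free and ergodic and $h(T|\cZ)>0$, then $T$ has a Bernoulli factor independent of $\cZ$.}

\begin{theorem}\label{main}
Let $T$ be a free ergodic action of a countably infinite group with $h(T)>0$. Then $T$ is quasi-similar to $T_\Pi\times B$, by means of an operator that is the identity on $L^2(\Pi)$. In particular, every free ergodic action with trivial outer Pinsker algebra is quasi-similar to every Bernoulli action.
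\end{theorem}

\begin{proof}
Subadditivity gives $h(T|\Pi)\ge h(T)>0$. By Seward's theorem, (a) holds for $R=T_\Pi$. Condition (b) follows from the next lemma, and we apply Theorem~\ref{crit}. For the last assertion, note that $h(T)=0$ would put every set into $\Pi$.
\end{proof}

\begin{lemma}\label{orth}
Let $T$ be free and ergodic, and let $R$ be a factor whose $\sigma$-algebra $\cZ$ lies in $\Pi$. Then every $f\in L^2(X)$ orthogonal to $D(T|R)$ is $\Pi$-measurable.
\end{lemma}

The proof uses the random past, which appears in \cite{Ki} for amenable groups and in \cite{S2} for Rokhlin entropy. The passage to level sets is suggested by \cite{S3}. The last step is the random colouring argument of Ab\'ert and Weiss \cite{AW}, used here for the same purpose as in \cite{S2}.

\begin{proof}
Fix a real number $c$, and put $A=\{f>c\}$ and $a=\one_A$. We must show that $A\in\Pi$.

\emph{The set $A$ is determined by its random past.} On $\widehat X$, let $\cP_g$ be generated by $\cZ$, by all the $t_h$, and by the functions $a_h\one_{\{t_h<t_g\}}$, $h\in G$. Put $d=a-\E(a|\cP_e)$. Then $|d|\le1$ and $d_g=a_g-\E(a_g|\cP_g)$.

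On the event $\{t_h<t_g\}$, every generator of $\cP_h$, and also $a_h$, coincides with a $\cP_g$-measurable function. So $d_h\one_{\{t_h<t_g\}}$ is $\cP_g$-measurable. Let $F$ be finite and nonempty. For $g\in F$ let $\Omega_g$ be the event that $t_h<t_g$ for all $h\in F\setminus\{g\}$. These events partition $\widehat X$, and
$$\E(\one_{\Omega_g}d_F|\cP_g)=\one_{\Omega_g}\,d_{F\setminus\{g\}}\,\E(d_g|\cP_g)=0 .$$
Consequently $\E_Zd_F=0$, and Lemma~\ref{riesz} gives $\E(d|X)\in D(T|R)$.

It follows that $\int(f-c)d=0$. But $d\ge0$ on $A$ and $d\le0$ off $A$, so the integrand is nonnegative. Hence $d=0$ on $A$. Then $d\le0$ everywhere, and $\int d=0$ gives $d=0$. Thus $a$ is $\cP_e$-measurable.

\emph{The set $A$ is determined by a sparse sample.} For $W\subset G$ let $\A_W$ be generated by $\cZ$ and by $a_g$, $g\in W$. By Fubini's theorem, $A\in\A_{\{g:\,t_g<t_e\}}$ for almost all $t$. Let $0<\varepsilon<1/6$. Fixing a typical value $t_e=p\in(0,\varepsilon)$, we see that $A\in\A_W$ almost surely when each element of $G$ is put into $W$ independently with probability $p$.

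As finite sets $Q$ increase to $G$, the distance from $A$ to $\A_{W\cap Q}$ tends to zero almost surely. By dominated convergence there are a finite set $Q\subset G$ and sets $A_W\in\A_W$, $W\subset Q$, such that
\begin{equation}\label{sample}
\sum_{W\subset Q}p^{|W|}(1-p)^{|Q\setminus W|}\,\mu(A\triangle A_W)<\varepsilon .
\end{equation}

\emph{The sample can be taken inside $X$.} Since $T$ is free, there is a finite partition $\beta$ such that, for all $x$ outside a set of measure less than $\varepsilon$, the points $T_g^{-1}x$, $g\in Q$, lie in different atoms. Form a set $C$ by including each atom of $\beta$ independently with probability $p$, and put
$$W_C(x)=\{g\in Q:\ T_g^{-1}x\in C\},\qquad A'=\{x:\ x\in A_{W_C(x)}\}.$$
For each non-exceptional $x$, the random set $W_C(x)$ has the distribution used in \eqref{sample}. So the expectation of $\mu(A\triangle A')$ is less than $2\varepsilon$, while that of $\mu(C)$ is $p<\varepsilon$. Fix $C$ with $\mu(C)+\mu(A\triangle A')<3\varepsilon$.

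The set $\{W_C=W\}$ belongs to $\sigma_G(\{C\})$, and on it $a_g=T_g\one_{A\cap C}$ for all $g\in W$. Hence $A'\in\sigma_G(\{C,A\cap C\})\vee\cZ$. If $\gamma$ is the partition generated by $C$, $A\cap C$ and $A\triangle A'$, then
$$A\in\sigma_G(\gamma)\vee\Pi,\qquad H(\gamma)\le3H(3\varepsilon,1-3\varepsilon).$$
Since $\varepsilon$ is arbitrary and $h(\Pi)=0$, we conclude that $A\in\Pi$.
\end{proof}

\section{Non-Bernoulli actions in the Bernoulli class}

\noindent\textbf{Amenable groups.}
Here Theorem~\ref{main} has a converse. In the next theorem, entropy and Pinsker factors are understood in the classical sense of Kolmogorov and Sinai.

\begin{theorem}\label{amen}
Let $T$ and $S$ be free ergodic actions of a countably infinite amenable group, and let $T$ have positive entropy. Then $T$ and $S$ are quasi-similar if and only if $S$ has positive entropy and the Pinsker factors of $T$ and $S$ are quasi-similar. In particular, a free ergodic action is quasi-similar to a Bernoulli action if and only if it has completely positive entropy.
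\end{theorem}

\begin{proof}
Let $\Pi_0$ be the classical Pinsker algebra of $T$. The factor $\sigma_G(\gamma)$ has classical entropy at most $H(\gamma)$. Hence $\Pi\subset\Pi_0$, and positive classical entropy implies $h(T)>0$. Bernoulli actions are disjoint from zero-entropy actions (see \cite{P} for automorphisms and \cite{GTW} for amenable groups), so $D(T)$ is orthogonal to $L^2(\Pi_0)$. Together with Lemma~\ref{orth} this gives
\begin{equation}\label{pinsker}
D(T)^\perp=L^2(\Pi_0)=L^2(\Pi).
\end{equation}
The same holds for $S$. In particular, the entropy of $S$ is positive exactly when $D(S)\ne\{0\}$.

Suppose that $S$ has positive entropy and that $J$ is a quasi-similarity between the Pinsker factors. Then $J\otimes I$ is a quasi-similarity between $T_\Pi\times B$ and $S_\Pi\times B$. By Theorem~\ref{main}, $T$ and $S$ are quasi-similar.

Conversely, let $J$ be a quasi-similarity from $T$ to $S$. By the definition of $D$,
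$$JD(T)\subset D(S),\qquad J^*D(S)\subset D(T).$$
The first inclusion gives $D(S)\neq\{0\}$. The second gives $JD(T)^\perp\subset D(S)^\perp$. So $J$ respects the decompositions $L^2=\overline D\oplus D^\perp$, and each of its two blocks is injective with dense range. By \eqref{pinsker}, the second block is a Markov operator intertwining the Pinsker factors.

For the last assertion take a Bernoulli action for $T$. Its Pinsker factor is a point, and only a point is quasi-similar to a point.
\end{proof}

For automorphisms, Theorem~\ref{amen} and the invariance of the K-property \cite{FL} show that the quasi-similarity class of the Bernoulli shifts consists precisely of the K-automorphisms. It thus contains the uncountable family of pairwise non-isomorphic K-automorphisms of equal entropy constructed by Ornstein and Shields \cite{OS}. It also contains the $T,T^{-1}$ transformation, which is not even loosely Bernoulli \cite{Ka}.

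\medskip\noindent\textbf{Non-amenable groups.}
Bowen proved that over a countable non-amenable group every Bernoulli action is a factor of every other \cite{B2}. The inverse limit used below is a version of his zero-entropy construction from \cite{B1}.

\begin{theorem}\label{nonamen}
Every countable non-amenable group has a free ergodic action of zero Rokhlin entropy that is quasi-similar to all its Bernoulli actions.
\end{theorem}

\begin{proof}
Take Bernoulli actions $B^{(j)}$ whose base partitions $\gamma_j$ satisfy $H(\gamma_j)<2^{-j}$, and choose factor maps $B^{(j+1)}\to B^{(j)}$. Their inverse limit $T$ is free and ergodic. For each $i$ the partition $\bigvee_{j>i}\gamma_j$ is generating and has entropy less than $2^{-i}$. Hence $h(T)=0$.

The action $T$ has a Bernoulli factor. The space $D(T)$ contains each $D(B^{(j)})$, so by Lemma~\ref{marker} it is dense among the functions of mean zero. Theorem~\ref{crit} applies with $Z$ a point.
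\end{proof}

Bernoulli actions of sofic groups have positive Rokhlin entropy (see \cite[Section 1]{S1}). For non-amenable sofic groups, such as free groups of rank at least two, the action just constructed is therefore not Bernoulli, and zero entropy is not an invariant of quasi-similarity.

We have not classified the actions of zero entropy, to which Theorem~\ref{amen} reduces the amenable case. Also, our operators are obtained from convex combinations, so the corresponding joinings need not be ergodic, whereas the basic joinings of \cite{RT} are. \emph{Can a non-Bernoulli K-automorphism be quasi-similar to a Bernoulli shift through an ergodic joining?}

\begin{thebibliography}{99}

\bibitem{V} A.~M. Vershik, Polymorphisms, Markov processes, and quasi-similarity, Discrete Contin. Dyn. Syst. 13 (2005); arXiv:math/0409492.

\bibitem{RT} V.~V. Ryzhikov, J.-P. Thouvenot, Quasi-similarity, entropy and disjointness of ergodic actions, Funktsional. Anal. i Prilozhen. 58:1 (2024), 117--124; arXiv:2303.09546.

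\bibitem{FL} K. Fr\k{a}czek, M. Lema\'nczyk, A note on quasi-similarity of Koopman operators, J. London Math. Soc. 82 (2010); arXiv:0903.3109.

\bibitem{P} M.~S. Pinsker, Dynamical systems with completely positive or zero entropy, Dokl. Akad. Nauk SSSR 133 (1960).

\bibitem{O} D.~S. Ornstein, A mixing transformation for which Pinsker's conjecture fails, Adv. Math. 10 (1973).

\bibitem{Au} T. Austin, Measure concentration and the weak Pinsker property, Publ. Math. IH\'ES 128 (2018); arXiv:1705.00302.

\bibitem{Bo} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, Ann. Inst. Fourier 20 (1970).

\bibitem{BKS} R. Burton, M. Keane, J. Serafin, Residuality of dynamical morphisms, Colloq. Math. 84/85 (2000).

\bibitem{AS} A. Alpeev, B. Seward, Krieger's finite generator theorem for actions of countable groups III, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1705.09707.

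\bibitem{S1} B. Seward, Positive entropy actions of countable groups factor onto Bernoulli shifts, J. Amer. Math. Soc. 33 (2020); arXiv:1804.05269.

\bibitem{Ki} J.~C. Kieffer, A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space, Ann. Probab. 3 (1975).

\bibitem{S2} B. Seward, Weak containment and Rokhlin entropy, Geom. Funct. Anal. 28 (2018); arXiv:1602.06680.

\bibitem{S3} B. Seward, The Koopman representation and positive Rokhlin entropy, arXiv:1804.05270.

\bibitem{AW} M. Ab\'ert, B. Weiss, Bernoulli actions are weakly contained in any free action, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem{GTW} E. Glasner, J.-P. Thouvenot, B. Weiss, Entropy theory without a past, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem{OS} D.~S. Ornstein, P.~C. Shields, An uncountable family of K-automorphisms, Adv. Math. 10 (1973).

\bibitem{Ka} S.~A. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, Ann. of Math. 115 (1982).

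\bibitem{B2} L. Bowen, Finitary random interlacements and the Gaboriau--Lyons problem, Geom. Funct. Anal. 29 (2019); arXiv:1707.09573.

\bibitem{B1} L. Bowen, Zero entropy is generic, Entropy 18 (2016); arXiv:1603.02621.

\end{thebibliography}

\end{document}
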